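\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{xcolor}
\usepackage{mdframed}
\usepackage{tikz}
\usepackage[colorlinks,linkcolor=red!50!black,citecolor=green!40!black]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{claim}[lemma]{Claim}
\newtheorem{fact}[lemma]{Fact}
\newtheorem{observation}[lemma]{Observation}
\newtheorem{definition}[lemma]{Definition}
\newtheorem*{lemma*}{Lemma}
\newtheorem*{mdresult}{Main Result}
\newenvironment{result}{\begin{mdframed}[backgroundcolor=lightgray!40,hidealllines=true]\begin{mdresult}}{\end{mdresult}\end{mdframed}}

\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bits}{\{0,1\}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\lab}{\mathrm{lab}}
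\newcommand{\step}{\mathrm{step}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\run}{\mathrm{run}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\sL}{\mathrm{L}}
\newcommand{\sR}{\mathrm{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}

\title{A Super-Polylogarithmic Adaptive Lower Bound\\ for Testing Monotonicity on Posets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
How many queries does it take to test whether a \textbf{Boolean} function on a known $n$-element partial order is monotone? We give new lower bounds that hold for \textbf{adaptive} testers with two-sided error:
\begin{itemize}
\item There is an absolute constant $\eps>0$ such that, on some $n$-element posets, every $\eps$-tester makes $2^{\Omega((\log n/\log\log n)^{1/3})}$ queries.
\item No tester for general posets has query complexity $n^{o(1)}\cdot\poly(1/\eps)$.
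\end{itemize}
For constant $\eps$, the best bounds for adaptive testers have been $\Omega(\log n/\log\log n)$ and $O(\sqrt n)$, both going back to Fischer et al.\ (STOC 2002). Our first bound shows that adaptivity cannot bring the complexity down to $\poly(\log n)$. Both bounds also apply to testing assignments of a fixed 2-CNF formula.

The proof shows that, as in two-pass streaming lower bounds, the special matching of a Ruzsa--Szemer\'edi-type graph can be hidden behind gadgets that depend on many secret bits, while losing only a constant factor in its size.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents
\clearpage

\section{Introduction}\label{sec:intro}

Monotonicity testing~\cite{EKKRV00,GGLRS00} is among the oldest problems in property testing. A partially ordered set (poset) $P$ with $n$ elements is known in advance, and an algorithm has query access to a function $f$ on $P$. It should accept if $f$ is monotone, and reject if at least $\eps n$ values of $f$ must be changed to make it monotone. This paper is about \emph{Boolean} functions on \emph{arbitrary} posets.

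The problem has been studied on many specific domains, including the line~\cite{EKKRV00,Fis04}, the hypercube~\cite{GGLRS00,BB16,CWX17,KMS18,CCCPS25}, hypergrids~\cite{CS14}, and posets with sparse transitive-closure spanners~\cite{BGJRW12}. On lines, hypercubes and hypergrids, the query complexity for constant $\eps$ is at most polylogarithmic in the size of the domain.

Much less is known about \textbf{lower bounds on general posets}. Their study was begun by Fischer, Lehman, Newman, Raskhodnikova, Rubinfeld and Samorodnitsky~\cite{FLNRRS02}, who gave a tester with $O(\sqrt{n/\eps})$ queries for every poset. They also constructed Ruzsa--Szemer\'edi (RS) graphs~\cite{RS78} with many induced matchings of linear size, and deduced that \emph{non-adaptive} testers need $n^{\Omega(1/\log\log n)}$ queries. Since $q$ adaptive Boolean queries can be simulated by $2^q$ non-adaptive ones, this gives a bound of $\Omega(\log n/\log\log n)$ for adaptive testers. To our knowledge, that bound has not been improved. It has thus remained possible that every poset has an adaptive tester with polylogarithmically many queries.

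\subsection{Our Contribution}

We rule out this possibility.

\begin{result}[Corollary~\ref{cor:main}]
There is an absolute constant $\eps>0$ such that for every large $n$, some $n$-element poset requires
\[
2^{\Omega\left((\log n/\log\log n)^{1/3}\right)}
\]
queries for $\eps$-testing monotonicity of Boolean functions, even for adaptive testers with two-sided error. Moreover, for every constant $C$ there is a $\delta>0$ such that for every large $n$, some $n$-element poset and some $\eps$ require $n^{\delta}/\eps^{C}$ queries.
\end{result}

The two parts address different ranges of $\eps$.
\begin{itemize}
\item \emph{Constant distance.} The bound exceeds every power of $\log n$. In comparison, the nearly optimal adaptive bounds for the hypercube~\cite{CCCPS25} are of the form $(\log n)^{1/2-o(1)}$ in terms of the domain size. Even with real values, the line and hypergrids give only $\Omega(\log n)$~\cite{Fis04,CS14}.
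\item \emph{Small distance.} The bound is polynomial in $n$, and stays so after dividing by any fixed power of $1/\eps$. The $O(\sqrt{n/\eps})$ tester of~\cite{FLNRRS02} therefore cannot be improved to $n^{o(1)}\cdot\poly(1/\eps)$.
\end{itemize}
We do not determine the exact complexity. For constant $\eps$, our bound is smaller than the non-adaptive one, and both are far from $\sqrt n$.

\paragraph{Why general posets?} As shown in~\cite{FLNRRS02}, this problem is equivalent to several others: testing whether an assignment satisfies a fixed 2-CNF formula, and testing whether a set is a vertex cover or a clique of a fixed graph. It is also a basic source of hardness in the classification of testable Boolean constraint satisfaction problems~\cite{BY13}. For 3-CNF formulas, linear lower bounds against adaptive testers have long been known~\cite{BHR05}. For 2-CNF formulas, it was not known that such testers need more than logarithmically many queries.

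\subsection{Our Techniques and Comparison with Prior Work}\label{sec:tech}

We draw on three earlier lines of work: $(i)$ the RS-graph lower bound of~\cite{FLNRRS02}, $(ii)$ the goal of hiding the special matching in the two-pass streaming lower bound of~\cite{Ass22}, and $(iii)$ the random terms used in hypercube lower bounds~\cite{BB16,CWX17}. The discussion in this subsection is informal.

\paragraph{$(i)$ The non-adaptive lower bound of~\cite{FLNRRS02}.} Take a bipartite graph whose edges split into $t$ induced matchings of linear size, and view it as a poset. Choose one special matching at random. Vertices outside it get values that cannot take part in a violation. The two ends of each special edge get random bits, which are equal in a yes-instance and opposite in a no-instance. A tester learns nothing about the answer unless it queries both ends of a special edge. In the graphs of~\cite{FLNRRS02}, vertices are points of a grid and each matching moves along one of many nearly orthogonal directions. We use the same kind of geometry.

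The weakness of this instance is that one index $j\in[t]$ determines the whole special matching. An adaptive tester can identify $j$ from a few random samples and then query the special edges directly.

\paragraph{$(ii)$ The hiding gadgets of~\cite{Ass22}.} The streaming lower bound of Goel, Kapralov and Khanna~\cite{GKK12} has the same weakness against a second pass. Assadi~\cite{Ass22} repaired it by encoding a random binary matrix in an RS graph, with one column per induced matching. Each bit says whether a pair of edges is wired straight or crossed. He then chained $k$ bits of one column into a gadget, whose endpoint cannot be predicted without knowing all $k$ bits. These gadgets switch vertices on and off. Importantly, they cost only a constant factor in the relative size of the special matching.

We carry over the goal of hiding the special matching. Our gadgets resemble these, with two differences. First, a tester knows the graph, so the matrix must be encoded in the function. Second, the gadget of~\cite{Ass22} outputs the XOR of its bits and so has two possible endpoints, and a tester can try both. We need a gadget with exponentially many possible endpoints. As a result, we do not use the Fourier-analytic XOR lemma of~\cite{Ass22}.

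\paragraph{$(iii)$ Random terms on the hypercube~\cite{BB16,CWX17}.} Adaptive lower bounds for the hypercube use random DNFs~\cite{Tal96}. There are many terms, each satisfied by few points, and a point that satisfies exactly one term takes its value from randomness attached to that term. A query is then informative only about the terms it satisfies. We use this uniqueness rule as well. On the hypercube, however, there are only $\log n$ edge directions, so these bounds cannot exceed $\poly(\log n)$.

\subsubsection*{Our Approach}

Our graph has $t=2^{\Theta(k)}$ edge types, and each vertex has a $k$-coordinate \emph{label} for every type. An edge of type $j$ either keeps each coordinate of the $j$-th label (straight) or sends it to its antipode (crossed). The graph contains all $2^k$ such wirings. All other labels move only slightly along the edge.

The function encodes a random matrix $X\in\bits^{k\times t}$. For each $j$ we place two \emph{switches}, which are small balls in the space of $j$-th labels. The first has a random center. The second is obtained from the first by the wiring in column $j$ of $X$; see Figure~\ref{fig:switch}. A vertex is active if it lies in a switch for its side and is not close to any switch with another index. The special matching joins the two switches of each index. Each switch carries a bit, and the XOR of the two bits of an index tells whether we are in a yes- or a no-instance.

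\begin{figure}[h]
\centering
\begin{tikzpicture}[scale=0.85]
\foreach \x in {0,6}{
  \draw[fill=black!8] (\x,0) circle (0.85);
  \draw[fill=black!25] (\x,0) circle (0.6);
}
\foreach \x in {3,9}{\draw[dashed] (\x,0) circle (0.85);}
\node at (0,0) {$\alpha_j$};
\node at (6,0) {$\beta_j$};
\node at (11,0) {$\cdots$};
\draw[->,thick] (0.45,0.75) to[bend left=25] node[above] {column $j$ of $X$} (5.55,0.75);
\end{tikzpicture}
\caption{The two switches of index $j$, each with a core (dark) and a margin (light). Given the first switch, the second has $2^k$ possible centers, and any one query detects it with probability $2^{-\Omega(k)}$.}
\label{fig:switch}
\end{figure}

There is no longer a single special index to learn, since different vertices use different types. A tester can easily find one switch of an index, but finding the other amounts to guessing most of a column of $X$.

The main difficulty is to keep the special matching of linear size. Edges of other types perturb a label, so each switch needs a margin around it, and vertices in the margin are wasted. Losing a constant factor in each of the $k$ coordinates would leave only a $2^{-\Omega(k)}$ fraction of the vertices. We let all $k$ coordinates share one $\ell_1$ margin, and choose the radius by ball growing (as in~\cite{Awe85}). The total loss is then a constant when each coordinate is computed from a block of dimension $\Theta(k^2)$. This gives $\log n=\Theta(k^3\log k)$ and explains the exponent $1/3$.

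\subsection{Recent Related Work}

Yoshida~\cite{Yos26} recently introduced a relaxation of RS graphs and used it to prove polynomial lower bounds for testing \emph{real-valued} functions on posets. Those bounds do not apply to Boolean functions and, as far as we know, concern testers that are non-adaptive or have one-sided error. In streaming, the approach of~\cite{Ass22} has been followed by lower bounds for more passes~\cite{AS23,LNNS26}. We do not use those results.

\section{Preliminaries}

\paragraph{Notation.} We write $[t]=\{1,\dots,t\}$, and logarithms are to base $2$. Column $j$ of a matrix $X$ is denoted by $X^j$. Apart from the inequalities of Markov and Chebyshev, the only outside result in our proofs is the following.

\begin{fact}[\cite{Hoe63}]\label{fact:hoeffding}
Let $Y$ be a sum of $m$ independent random variables, each taking values in an interval of length $c$. For $z>0$, each of $\Pr[Y\ge\mathbb{E}Y+z]$ and $\Pr[Y\le\mathbb{E}Y-z]$ is at most $\exp(-2z^2/(mc^2))$.
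\end{fact}

\subsection{Monotonicity Testing}

Let $P$ be a poset with $n$ elements. A function $f:P\to\bits$ is \emph{monotone} if $u\preceq v$ implies $f(u)\le f(v)$. It is \emph{$\eps$-far} if it differs from every monotone function on at least $\eps n$ elements.

An \emph{$\eps$-tester} for $P$ is a randomized algorithm with query access to $f$. It must accept each monotone function, and reject each $\eps$-far function, with probability at least $2/3$. It knows $P$, may choose its queries adaptively, and has unlimited computation. We let $Q(P,\eps)$ be the least worst-case number of queries of an $\eps$-tester. This quantity is non-increasing in $\eps$.

A bipartite graph $(L,R,E)$ defines a poset on $L\cup R$ in which $u\prec v$ exactly when $u\in L$, $v\in R$ and $(u,v)\in E$. We call such a poset \emph{bipartite}. An edge $(u,v)$ is \emph{violated} if $f(u)=1$ and $f(v)=0$. The next fact is immediate.

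\begin{fact}\label{fact:violated}
A function on a bipartite poset is monotone if and only if no edge is violated. If there is a matching of $m$ violated edges, the function differs from every monotone function on at least $m$ elements.
\end{fact}

\subsection{Balls in the Discrete Torus}

Let $\ell$ and $k$ be positive integers. For $z\in\Z_{2\ell}$, let $\norm z\in\{0,\dots,\ell\}$ be the distance from $z$ to $0$ on the cycle $\Z_{2\ell}$. For $z\in\Z_{2\ell}^k$, let $\norm z=\sum_{s=1}^k\norm{z_s}$. This function is symmetric and satisfies the triangle inequality. We write $\vol(\rho)$ for the fraction of points $z\in\Z_{2\ell}^k$ with $\norm z\le\rho$.

A \emph{mask} is a vector $\lambda\in\bits^k$. Adding $\ell\lambda$ to a point sends the coordinates selected by $\lambda$ to their antipodes. Note that $\ell\lambda=-\ell\lambda$ in $\Z_{2\ell}^k$.

\begin{lemma}\label{lem:mask}
For every $z\in\Z_{2\ell}^k$ and a uniformly random mask $\lambda$,
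\[
\Pr\bigl[\norm{z+\ell\lambda}\le k\ell/4\bigr]\le e^{-k/8}.
\]
Consequently, $\vol(k\ell/4)\le e^{-k/8}$.
\end{lemma}
\begin{proof}
We have $\norm{z_s}+\norm{z_s+\ell}=\ell$ for each $s$. The variables $\norm{z_s+\ell\lambda_s}$ are therefore independent, lie in $[0,\ell]$, and have mean $\ell/2$. Apply Fact~\ref{fact:hoeffding} with deviation $k\ell/4$. The second statement follows by averaging over $z$.
\end{proof}

\section{A New Family of Instances: Encoded Switches}\label{sec:construction}

We first fix the parameters and build the poset. We then define the switches and the two input distributions, and show that one is monotone and the other is far from monotone.

\subsection{Parameters}

Fix integers $k\ge120$ and $h\ge1$. The first is the number of secret bits per gadget, and the second controls the width of the margins. Set
\[
\ell:=1024h^2,\qquad \eta:=4k\sqrt\ell=128kh,\qquad\text{so that}\qquad h\eta=k\ell/8.
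\]

\begin{lemma}\label{lem:radius}
There is a radius $\rho$ with $\rho+\eta\le k\ell/4$ such that $p:=\vol(\rho)$ and $p^+:=\vol(\rho+\eta)$ satisfy
\[
8^{-k}\le p\le p^+\le e^{-k/8}\qquad\text{and}\qquad p^+\le 8^{k/h}\cdot p.
\]
\end{lemma}
\begin{proof}
Let $\rho_i=k\ell/8+i\eta$ for $0\le i\le h$, so that $\rho_h=k\ell/4$. The ball of radius $\rho_0$ contains every $z$ with $\norm{z_s}\le\ell/8$ for all $s$. Hence
\[
\vol(\rho_0)\ge\Bigl(\frac{\ell/4+1}{2\ell}\Bigr)^k\ge 8^{-k}.
\]
The $h$ ratios $\vol(\rho_{i+1})/\vol(\rho_i)$ thus have product at most $8^k$, and one of them is at most $8^{k/h}$. Take $\rho=\rho_i$ for this $i$. The bound $p^+\le e^{-k/8}$ follows from Lemma~\ref{lem:mask}.
\end{proof}

We fix this $\rho$, and set the number of edge types to $t:=\lfloor1/(1000p^+)\rfloor$. Since $1/p^+\ge e^{15}>3\cdot10^6$, we have
\begin{equation}\label{eq:t}
3000\le t\le 8^k\qquad\text{and}\qquad \frac1{2000}\le t\,p^+\le\frac1{1000}.
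\end{equation}

\subsection{The Mask Graph}

Each edge type is described by $k$ sign vectors. Distinct types need to be nearly orthogonal only on average over these $k$ vectors.

\begin{lemma}\label{lem:directions}
There are vectors $a_{j,s}\in\{-1,1\}^\ell$, for $j\in[t]$ and $s\in[k]$, such that for all $i\ne j$,
\[
\sum_{s=1}^k\bigl|\ip{a_{i,s}}{a_{j,s}}\bigr|\le\eta .
\]
\end{lemma}
\begin{proof}
Choose the vectors independently and uniformly. The left side equals the maximum of $\sum_s\sigma_s\ip{a_{i,s}}{a_{j,s}}$ over $\sigma\in\{-1,1\}^k$. For fixed $i\neq j$ and $\sigma$, this is a sum of $k\ell$ independent uniform signs. By Fact~\ref{fact:hoeffding}, it exceeds $\eta$ with probability at most $\exp(-\eta^2/(2k\ell))=e^{-8k}$. A union bound over $i$, $j$ and $\sigma$ bounds the failure probability by $t^2\,2^k e^{-8k}\le(128/e^8)^k<1$.
\end{proof}

\begin{definition}[\textbf{Mask Graph}]\label{def:graph}
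Fix vectors as in Lemma~\ref{lem:directions}, and let $V:=(\Z_{2\ell}^\ell)^k$. We write a point of $V$ as $x=(x_1,\dots,x_k)$ with $x_s\in\Z_{2\ell}^\ell$. For $j\in[t]$ and a mask $\lambda$, define
\[
\lab_j(x):=\bigl(\ip{a_{j,1}}{x_1},\dots,\ip{a_{j,k}}{x_k}\bigr)\in\Z_{2\ell}^k,
\qquad
\step_j(\lambda):=(\lambda_1a_{j,1},\dots,\lambda_ka_{j,k})\in V .
\]
The \textbf{mask graph} $G=(L,R,E)$ has two copies $L$ and $R$ of $V$ as its sides. For every $x\in V$, $j\in[t]$ and mask $\lambda$, it has an edge of \textbf{type} $j$ from $x\in L$ to $x+\step_j(\lambda)\in R$.
\end{definition}

An edge may have more than one type. When we speak of the labels of a vertex, we identify it with its point in $V$. The graph has $n_0:=2(2\ell)^{k\ell}$ vertices and maximum degree at most $t2^k\le16^k$.

\begin{observation}\label{obs:labels}
Let $j\in[t]$, let $x\in V$, and let $y=x+\step_j(\lambda)$. Then:
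\begin{enumerate}[label=$(\roman*)$]
\item every value in $\Z_{2\ell}^k$ has the same number of preimages under $\lab_j$;
\item $\lab_j(y)=\lab_j(x)+\ell\lambda$;
\item $\norm{\lab_i(y)-\lab_i(x)}\le\eta$ for every $i\neq j$.
\end{enumerate}
\end{observation}
\begin{proof}
The map $\lab_j$ is a group homomorphism, and it is onto because the entries of each $a_{j,s}$ are $\pm1$. This gives $(i)$. Coordinate $s$ of $\lab_i(y)-\lab_i(x)$ equals $\lambda_s\ip{a_{i,s}}{a_{j,s}}$ modulo $2\ell$. For $i=j$ this is $\ell\lambda_s$, which gives $(ii)$. For $i\ne j$, Lemma~\ref{lem:directions} gives $(iii)$.
\end{proof}

\subsection{Switches and Active Vertices}

\begin{definition}[\textbf{Encoded Switches}]\label{def:switch}
Let $X\in\bits^{k\times t}$ and $\alpha_1,\dots,\alpha_t\in\Z_{2\ell}^k$. For each $j\in[t]$ there are two \textbf{switches} of \textbf{index} $j$:
\begin{itemize}
\item the switch $(j,\sL)$, with center $\alpha_j$;
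\item the switch $(j,\sR)$, with center $\beta_j:=\alpha_j+\ell X^j$.
\end{itemize}
Consider a switch of index $j$ with center $c$. A point $x\in V$ \textbf{triggers} it if $\norm{\lab_j(x)-c}\le\rho$, and \textbf{touches} it if $\norm{\lab_j(x)-c}\le\rho+\eta$.
\end{definition}

\begin{definition}[\textbf{Active Vertices}]\label{def:active}
A vertex of $L$ is \textbf{$j$-active} if it triggers $(j,\sL)$ and touches no switch of another index. A vertex of $R$ is \textbf{$j$-active} if it triggers $(j,\sR)$ and touches no switch of another index.
\end{definition}

A point that triggers a switch also touches it, so a vertex is $j$-active for at most one $j$. The next lemma plays the role that inducedness plays in an RS graph.

\begin{lemma}\label{lem:induced}
If an edge of $G$ joins an $i$-active vertex $u\in L$ to a $j$-active vertex $v\in R$, then $i=j$.
\end{lemma}
\begin{proof}
Suppose $i\ne j$, and let $r$ be a type of the edge. If $r\ne i$, then Observation~\ref{obs:labels}$(iii)$ gives
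\[
\norm{\lab_i(v)-\alpha_i}\le\norm{\lab_i(v)-\lab_i(u)}+\norm{\lab_i(u)-\alpha_i}\le\eta+\rho .
\]
So $v$ touches $(i,\sL)$ and is not $j$-active. Otherwise $r=i\ne j$, and in the same way $\norm{\lab_j(u)-\beta_j}\le\eta+\rho$. So $u$ touches $(j,\sR)$ and is not $i$-active. Both cases are contradictions.
\end{proof}

\subsection{The Input Distributions}

\begin{definition}[\textbf{Distributions $\D_0$ and $\D_1$}]\label{def:dist}
For $\theta\in\bits$, a function $f\sim\D_\theta$ on $G$ is sampled as follows.
\begin{enumerate}
\item Choose the matrix $X$, the centers $\alpha_1,\dots,\alpha_t$, and bits $b_1,\dots,b_t$ independently and uniformly.
\item Give the switch $(j,\sL)$ the \textbf{value} $b_j$, and give $(j,\sR)$ the value $b_j\oplus\theta$.
\item For $u\in L$, let $f(u)=b_j$ if $u$ is $j$-active, and $f(u)=0$ if $u$ is not active.
\item For $v\in R$, let $f(v)=b_j\oplus\theta$ if $v$ is $j$-active, and $f(v)=1$ if $v$ is not active.
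\end{enumerate}
\end{definition}

\begin{observation}\label{obs:ind}
Let $w$ be either switch of index $j$, with center $c$ and value $b$. Let $W$ be the list of all $(\alpha_i,X^i,b_i)$ with $i\ne j$. Then:
\begin{enumerate}[label=$(\roman*)$]
\item $c$, $b$, $X^j$ and $W$ are mutually independent and uniform;
\item the other switch of index $j$ has center $c+\ell X^j$;
\item every fixed point of $V$ touches $w$ with probability $p^+$.
\end{enumerate}
\end{observation}
\begin{proof}
For $w=(j,\sL)$, the first two parts hold by definition. For $w=(j,\sR)$, the map $(\alpha_j,X^j,b_j)\mapsto(\beta_j,X^j,b_j\oplus\theta)$ is a bijection, and $\alpha_j=\beta_j+\ell X^j$. Part $(iii)$ holds because $c$ is uniform.
\end{proof}

\begin{lemma}\label{lem:yes}
Every function in the support of $\D_0$ is monotone.
\end{lemma}
\begin{proof}
Both ends of a violated edge must be active. By Lemma~\ref{lem:induced}, they are $j$-active for the same $j$. They then both have value $b_j$, so the edge is not violated.
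\end{proof}

\begin{lemma}\label{lem:no}
With probability at least $19/20$, a function $f\sim\D_1$ has a matching of at least $2^{-15-3k/h}\cdot n_0$ violated edges.
\end{lemma}
\begin{proof}
A \emph{candidate} is a pair $(j,x)$ in which $x\in V$ triggers $(j,\sL)$. Its edge joins $x\in L$ to $y=x+\step_j(X^j)\in R$. By Observation~\ref{obs:labels}$(ii)$,
\[
\lab_j(y)-\beta_j=\lab_j(x)-\alpha_j,
\]
so $y$ triggers $(j,\sR)$. By Observation~\ref{obs:labels}$(i)$, each index has exactly $p|V|$ candidates. The total number of candidates is thus always $N:=tp|V|$.

Call a candidate \emph{spoiled} if $x$ or $y$ touches a switch of index other than $j$. Both ends of an unspoiled candidate are $j$-active. The edges of unspoiled candidates form a matching: active vertices of different indices are distinct, and for a fixed index the map $x\mapsto y$ is injective. Such an edge is violated when $b_j=1$.

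Condition on $(\alpha_j,X^j)$, which fixes the candidates of index $j$ and their edges. The $2(t-1)$ other switches are independent of this choice. By Observation~\ref{obs:ind}$(iii)$ and~\eqref{eq:t}, each of these candidates is spoiled with probability at most $4tp^+\le1/250$. The expected number of spoiled candidates is therefore at most $N/250$. By Markov's inequality, it exceeds $N/8$ with probability at most $8/250$.

By Chebyshev's inequality, fewer than $t/4$ of the bits $b_j$ equal $1$ with probability at most $4/t$. Since $8/250+4/t<1/20$, with probability at least $19/20$ neither event occurs. In that case the number of violated edges in the matching is at least
\[
\frac N4-\frac N8=\frac{tp^+}{8}\cdot\frac{p}{p^+}\cdot\frac{n_0}{2}\ \ge\ \frac{8^{-k/h}}{32000}\cdot n_0\ \ge\ 2^{-15-3k/h}\cdot n_0,
\]
by~\eqref{eq:t} and Lemma~\ref{lem:radius}.
\end{proof}

\section{The Lower Bound for Adaptive Testers}\label{sec:lower}

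This section proves the following theorem.

\begin{theorem}\label{thm:main}
Let $k\ge120$ and $h\ge1$ be integers, and let $\ell=1024h^2$. For every $n\ge2(2\ell)^{k\ell}$, there is an $n$-element bipartite poset $P$ of maximum degree at most $16^k$ such that
\[
Q\bigl(P,\,2^{-16-3k/h}\bigr)>e^{k/16}.
\]
\end{theorem}

Choosing $k$ and $h$ in terms of $n$ and $\eps$ gives a single bound that covers both parts of the main result.

\begin{corollary}\label{cor:main}
There are absolute constants $c>0$ and $B_0$ with the following property. Let $0<\eps\le2^{-19}$, and let $n$ be such that $B:=\log n/\log(1/\eps)\ge B_0$. Then some $n$-element poset $P$ has
\[
Q(P,\eps)\ \ge\ (1/\eps)^{\,c\,(B/\log B)^{1/3}} .
\]
\end{corollary}
\begin{proof}
Let $g=\log(1/\eps)\ge19$. For a small constant $c_1\in(0,1)$ chosen below, set
\[
h=\bigl\lfloor c_1(B/\log B)^{1/3}\bigr\rfloor,\qquad k=\lfloor hg/19\rfloor .
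\]
If $B_0$ is large enough in terms of $c_1$, then $120\le h\le B$, $k\ge h$ and $k\ge hg/38$. Also $16+3k/h\le16+3g/19\le g$, so $\eps\le2^{-16-3k/h}$. For an absolute constant $C_1$,
\[
\log\bigl(2(2\ell)^{k\ell}\bigr)=1+1024h^2k\log(2048h^2)\le C_1h^3g\log h\le C_1c_1^3\,Bg=C_1c_1^3\log n .
\]
Choose $c_1$ so that $C_1c_1^3\le1$. Theorem~\ref{thm:main} then applies, and gives $Q(P,\eps)>e^{k/16}\ge(1/\eps)^{h/608}$.
\end{proof}

\paragraph{Implications of Corollary~\ref{cor:main}.}
\begin{itemize}
\item For \textbf{constant distance} $\eps=2^{-19}$, we have $B=(\log n)/19$. The bound is then $2^{\Omega((\log n/\log\log n)^{1/3})}$.

\item For \textbf{polynomially small distance}, fix any constant $C$. Choose a constant $B\ge B_0$ with $c(B/\log B)^{1/3}\ge C+1$, and let $\eps=n^{-1/B}$. For large $n$, the bound is at least $n^{1/B}/\eps^C$.

\item The same bounds hold for \textbf{2-CNF formulas and vertex covers}, through the encodings of~\cite{FLNRRS02}. A function on a bipartite poset is monotone exactly when it satisfies the clause $\neg f(u)\vee f(v)$ for every edge $(u,v)$. Equivalently, $\{u\in L:f(u)=0\}\cup\{v\in R:f(v)=1\}$ is a vertex cover. Both encodings preserve distances and queries. The bounds also hold for real-valued functions, since Fact~\ref{fact:violated} does not depend on the range.
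\end{itemize}

For constant $\eps$, our analysis of these posets is tight up to the constant in the exponent. If $f$ is $\eps$-far, then at least $\eps n$ elements lie on violated edges, because resetting those elements to $0$ on $L$ and $1$ on $R$ makes $f$ monotone. Querying $O(1/\eps)$ random elements together with their neighbors is therefore a tester, and it makes $O(16^k/\eps)$ queries.

\subsection{Setup and Notation}

We analyze algorithms that have a stronger oracle than $f$. When a vertex $x$ is queried, the oracle returns a \emph{report}. This is the list of all switches that $x$ touches, each with its name, center and value. The report determines $f(x)$, since the algorithm can compute the labels of $x$ and check Definition~\ref{def:active}.

We use the following terms.
\begin{itemize}
\item A \emph{strategy} is a deterministic algorithm that makes $q$ queries to this oracle and then accepts or rejects. We take it to be defined on every sequence of lists of switches, extending it arbitrarily to sequences that cannot occur.
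\item The \emph{transcript} is the sequence of queries and reports.
\item A transcript has a \emph{collision} if, for some $j$, both $(j,\sL)$ and $(j,\sR)$ appear in it. They may appear in the same report or in different ones.
\end{itemize}
We write $\Pr_\theta$ for probability over the random choices that define $\D_\theta$.

\subsection{Transcripts with and without Collisions}

\begin{lemma}[``One switch per index says nothing about $\theta$'']\label{lem:same}
For every strategy, each transcript $\tau$ without a collision has the same probability under $\Pr_0$ and $\Pr_1$.
\end{lemma}
\begin{proof}
If the queries in $\tau$ do not follow the strategy, or $\tau$ gives two values to one switch, then both probabilities are zero. Otherwise, $\tau$ occurs exactly when two conditions hold:
\begin{enumerate}[label=$(\alph*)$]
\item each query in $\tau$ touches exactly the switches listed for it, and these have the listed centers;
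\item each switch in $\tau$ has the listed value.
\end{enumerate}
Condition $(a)$ depends only on $X$ and $\alpha_1,\dots,\alpha_t$, so its probability does not depend on $\theta$. Suppose $\tau$ lists $m$ distinct switches. As there is no collision, they have $m$ distinct indices. Their values are thus independent uniform bits, which are also independent of $X$ and the centers. Given $(a)$, condition $(b)$ has probability $2^{-m}$ for both values of $\theta$.
\end{proof}

The central step is to show that adaptivity does not help in finding a collision.

\begin{lemma}[``Each switch hides its partner'']\label{lem:hiding}
For every strategy with $q$ queries and each $\theta\in\bits$,
\[
\Pr\nolimits_\theta[\text{the transcript has a collision}]\le\frac{q^2e^{-k/8}}{500}.
\]
\end{lemma}

The proof is in Section~\ref{sec:hiding}. We first derive the theorem from it.

\subsection{Concluding the Proof of Theorem~\ref{thm:main}}

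Let $P$ consist of $\lfloor n/n_0\rfloor$ disjoint copies of $G$, together with enough isolated elements to reach size $n$. The copies contain at least $n/2$ elements. Extend a function $f$ on $G$ to $P$ by repeating it on every copy and giving isolated elements the value $0$. Each query to the extension can be answered with at most one query to $f$.

Let $\eps=2^{-16-3k/h}$. By Lemma~\ref{lem:yes}, the extension of $f\sim\D_0$ is always monotone. By Lemma~\ref{lem:no} and Fact~\ref{fact:violated}, the extension of $f\sim\D_1$ is $\eps$-far with probability at least $19/20$.

Suppose $P$ has an $\eps$-tester with $q\le e^{k/16}$ queries. It accepts with probability at least $2/3$ under $\D_0$, and at most $1/3+1/20$ under $\D_1$. Fixing its random bits by averaging, we obtain a strategy with
\begin{equation}\label{eq:advantage}
\Pr\nolimits_0[\text{accept}]-\Pr\nolimits_1[\text{accept}]>1/4 .
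\end{equation}
The decision of a strategy is a function of its transcript. By Lemma~\ref{lem:same}, transcripts without a collision contribute equally to the two terms in~\eqref{eq:advantage}. The difference is therefore at most $\Pr_0[\text{collision}]$, which is at most $1/500$ by Lemma~\ref{lem:hiding}. This contradiction proves the theorem.\qed

\section{The Hiding Property of Encoded Switches (Lemma~\ref{lem:hiding})}\label{sec:hiding}

It remains to bound the probability of a collision.

\begin{lemma*}[Restatement of Lemma~\ref{lem:hiding}]
For every strategy with $q$ queries and each $\theta\in\bits$, the transcript has a collision with probability at most $q^2e^{-k/8}/500$.
\end{lemma*}

Fix the strategy and $\theta$. The queries depend on earlier reports, and so are not independent of the switches. We deal with this by comparing the real execution with executions in which some switches are left out of the reports.

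\paragraph{Notation.} For a set $S$ of switches, let $\run(S)$ be the execution of the strategy when the switches in $S$ are deleted from every report. All these executions use the same random choices, and $\run(\emptyset)$ is the real one. An execution \emph{touches} a switch if one of its queries does, whether or not that switch is reported.

\begin{claim}\label{clm:agree}
Let $w\notin S$. Then $\run(S)$ touches $w$ if and only if $\run(S\cup\{w\})$ does. In that case, the two executions make the same queries up to and including the first one that touches $w$.
\end{claim}
\begin{proof}
If the two executions have received the same reports so far, they make the same next query. If that query does not touch $w$, they again receive the same report. The claim follows by induction.
\end{proof}

Fix an index $j$, and let $w,w'$ be its two switches in either order. Let $\E(w,w')$ be the event that the real execution touches both, and that it first touches $w$ no later than it first touches $w'$. As in Observation~\ref{obs:ind}, let $c$ and $b$ be the center and value of $w$, and let $W$ be the random choices for all other indices.

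\begin{claim}\label{clm:first}
The execution $\run(\{w'\})$ touches $w$ with probability at most $qp^+$.
\end{claim}
\begin{proof}
By Claim~\ref{clm:agree}, this happens exactly when $\run(\{w,w'\})$ touches $w$. The latter execution is determined by $W$, which is independent of $c$. Given $W$, each of its $q$ queries is a fixed point, and touches $w$ with probability $p^+$.
\end{proof}

\begin{claim}\label{clm:second}
Conditioned on any values of $W$, $c$ and $b$, the execution $\run(\{w'\})$ is fixed, and it touches $w'$ with probability at most $qe^{-k/8}$.
\end{claim}
\begin{proof}
The reports in this execution involve only $w$ and the switches of other indices, so they are determined by $W$, $c$ and $b$. By Observation~\ref{obs:ind}, the column $X^j$ is still uniform under the conditioning, and $w'$ has center $c+\ell X^j$. A fixed query $x$ touches $w'$ only if
\[
\norm{(\lab_j(x)-c)+\ell X^j}\le\rho+\eta\le k\ell/4 .
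\]
By Lemma~\ref{lem:mask}, this has probability at most $e^{-k/8}$. Take a union bound over the $q$ queries.
\end{proof}

We can now finish the proof of Lemma~\ref{lem:hiding}. Suppose $\E(w,w')$ occurs. By Claim~\ref{clm:agree} with $S=\emptyset$, the execution $\run(\{w'\})$ makes the same queries as the real one up to and including the first query that touches $w'$. Hence $\run(\{w'\})$ touches both $w$ and $w'$. Whether it touches $w$ is determined by $W$, $c$ and $b$. Claims~\ref{clm:first} and~\ref{clm:second} therefore give
\[
\Pr\nolimits_\theta[\E(w,w')]\le qp^+\cdot qe^{-k/8}.
\]
A collision implies $\E(w,w')$ for one of the $t$ indices and one of the two orders of its switches. By~\eqref{eq:t},
\[
\Pr\nolimits_\theta[\text{collision}]\le2tp^+\cdot q^2e^{-k/8}\le\frac{q^2e^{-k/8}}{500},
\]
as required.\qed

\end{document}
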